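# Nonradial solutions of the Berestycki–Lions equation in dimensions two and three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $-\Delta u=g(u)$ has infinitely many nonradial solutions in $H^1(\mathbb R^N)$ for every $N\ge2$, under the Berestycki–Lions conditions alone. This answers a question of Berestycki and Lions in the remaining dimension $N=3$, and also in the plane. The nonlinearity is only continuous, $g(s)/s$ need not have a limit at $0$, and ground states need not be unique or nondegenerate. Critical growth below the usual energy threshold is also covered.

## 1. Introduction

Consider
$$-\Delta u=g(u),\qquad u\in H^1(\mathbb R^N),\quad N\ge 2. \tag{1.1}$$
Put $G(s)=\int_0^sg$, $2^*=2N/(N-2)$, and
$$I(u)=\tfrac12\int|\nabla u|^2-\int G(u),\qquad P(u)=\tfrac{N-2}2\int|\nabla u|^2-N\int G(u).$$
The Berestycki–Lions conditions are:

* **(g1)** $g$ is continuous and odd, and $-\infty<\liminf_{s\to0}g(s)/s\le\limsup_{s\to0}g(s)/s<0$.
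* **(g2)** If $N\ge3$, $\limsup_{s\to+\infty}g(s)/s^{2^*-1}\le0$. If $N=2$, $\limsup_{s\to+\infty}g(s)e^{-\mu s^2}\le0$ for all $\mu>0$.
* **(g3)** $G$ is positive somewhere.

Berestycki and Lions [3] found a ground state and infinitely many radial solutions for $N\ge3$; see [2] for $N=2$. They asked about the existence and multiplicity of nonradial solutions [3, Part II, §10.8].

**Previous results.** Under stronger hypotheses, nonradial solutions were found by Bartsch and Willem [1] for $N=4$ and $N\ge6$, and by Lorca and Ubilla [16] for $N=5$. Under (g1)–(g3), Mederski [18] obtained one nonradial solution for $N\ge4$ and infinitely many if also $N\neq5$; see also [13, 17]. He noted that $N=3$ remains open. Ji and Luo [15] recently obtained infinitely many for $N=5$. All these proofs use symmetries that are unavailable for $N\le3$.

For $N=2,3$, nonradial solutions come from the constructions of Musso, Pacard and Wei [20] and Ao, Musso, Pacard and Wei [21]. These use Lyapunov–Schmidt reduction, so they need a differentiable nonlinearity and a nondegenerate ground state.

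**Theorem 1.1.** *Let $N\ge2$ and assume (g1)–(g3). Then (1.1) has a sequence of bounded sign-changing solutions, none radial about any point, whose energies tend to $+\infty$.*

The cases $N=2,3$ are new, even for the existence of one nonradial solution. We prove a more general statement. Let $S_N$ be the Sobolev constant, and consider:

* **(g\*)** There are $\mu>0$ and $0\ne w\in H^1\cap L^\infty$ with $P(w)=0$ such that
$$\limsup_{s\to+\infty}\frac{g(s)}{s^{2^*-1}}<\mu,\quad \mu\|\nabla w\|_2^{4/(N-2)}<S_N^{N/(N-2)}\qquad(N\ge3),$$
$$\limsup_{s\to+\infty}g(s)e^{-\mu s^2}<\infty,\quad \mu\|\nabla w\|_2^2<4\pi\qquad(N=2).$$

Conditions (g1)–(g3) imply (g\*). Indeed, (g3) gives a compactly supported Lipschitz $w_0$ with $P(w_0)<0$. Then $P(tw_0)=0$ for some $t\in(0,1)$, and we take $\mu$ small.

By the estimates of [7], (g\*) also holds for $g(s)=-s+|s|^{q-2}s+|s|^{2^*-2}s$ when $N\ge3$ and $\max\{2,\frac4{N-2}\}<q<2^*$.

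**Theorem 1.2.** *Let $N\ge2$ and assume (g1) and (g\*). There is a compact set $\mathcal S\subset H^1$ of positive radial solutions, all of the same energy $c_*>0$, with the following property. For every large integer $k$, (1.1) has a bounded, sign-changing, nonradial solution $u_k$, invariant under $D_k\times O(N-2)$, where $D_k$ is the dihedral group. As $k\to\infty$,*
$$\Big\|u_k-\sum_{p\in Z_k}\sigma_pU_p(\cdot-p)\Big\|_\infty\to0,\qquad I(u_k)=c_*\,\#Z_k+o(1).$$
*Here $\sigma_p=\pm1$, $U_p\in\mathcal S$, and $Z_k\subset\mathbb R^2\times\{0\}$ has cardinality of order $k^2$ and minimal distance of order $\log k$.*

**Method.** We start from the idea of Cassani and Zhang [11] (see also [22]). One bounds all ground states uniformly, truncates the nonlinearity above this bound, and constructs solutions near the whole compact set of ground states, as in Byeon and Jeanjean [8]. The truncation is then removed by uniform convergence.

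In [11] a potential well holds the solution in place. Here only the exponentially small forces between bumps can do so. Section 3 determines the signs and logarithmic sizes of these forces without linearizing the equation. Section 4 gives a configuration for which this rough information suffices. It is a variant of the wheel in [20], with the number of spokes exponentially large in the distance between bumps. Section 5 is a deformation argument that tracks the centres of the bumps, in the spirit of [10].

**Conventions.** We write $\|\cdot\|$ for the norm of $H^1$ or its dual, and $W=-G$. We use interior $W^{2,q}$ estimates, the Harnack inequality and the strong maximum principle [12, Chapters 8–9]. We also use Bony's principle [4]: if $\Phi\in W^{2,q}_{\rm loc}$ for all $q<\infty$ has a local maximum at $x_0$, and $\mathsf A\ge0$ is a constant symmetric matrix, then $\operatorname{ess\,liminf}_{x\to x_0}\operatorname{tr}(\mathsf AD^2\Phi)\le0$.

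## 2. Ground states and truncation

Suppose first that $g$ is bounded and satisfies (g1) and (g3). Then $|g(s)|\le C|s|$, and $I,P\in C^1(H^1)$. The following facts are known [3, 6, 9, 14]; for $N=2$ see in particular [9, Proposition 4 and Remark 10].

* Every solution satisfies $P=0$.
* The number $c_*=\inf\{I(v):v\ne0,\ P(v)=0\}$ is positive and is attained by a solution.
* Every solution of energy $c_*$ is, up to sign and translation, positive, radial and nonincreasing.

Let $\mathcal S$ be the set of positive solutions of energy $c_*$ that are radial about $0$. For $U\in\mathcal S$ we have $\|\nabla U\|_2^2=NI(U)-P(U)=Nc_*$.

Fix $\delta,m_1,m_2>0$ with $m_1\le -g(s)/s\le m_2$ for $0<|s|\le\delta$. Then $U(0)>\delta$, and the radial equation gives
$$U'(r)^2-2W(U(r))=2(N-1)\int_r^\infty U'(t)^2\,\frac{dt}t\ \ge0. \tag{2.1}$$
If $U(R_U)=\delta$, it follows that
$$Nc_*\ge |\mathbb S^{N-1}|\,R_U^{N-1}\int_0^\delta\sqrt{2W(s)}\,ds. \tag{2.2}$$

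**Lemma 2.1 (truncation).** *Let $g$ satisfy (g1) and (g\*). For $\Theta>\|w\|_\infty$, let $g_\Theta=g$ on $[-\Theta,\Theta]$ and $g_\Theta(s)=g(\Theta)\operatorname{sign}s$ elsewhere. Then $g_\Theta$ satisfies (g1) and (g3), and its ground states are bounded in $L^\infty$ independently of $\Theta$.*

*Proof.* Since $P(w)=0$ and $G<0$ on $(0,\delta]$, $G$ is positive somewhere on the range of $w$. This gives (g3). Every ground state $U$ of $g_\Theta$ satisfies $\|\nabla U\|_2\le\|\nabla w\|_2$.

Let $N\ge3$. For $s\ge0$ we have $g_\Theta(s)\le\mu s^{2^*-1}+C\mathbf 1_{\{s>\delta\}}$, uniformly in $\Theta$. As in [5], test the equation with $U^{2\beta-1}$, where $\beta>1$ is close to $1$:
$$\Big(\frac{2\beta-1}{\beta^2}S_N-\mu\|U\|_{2^*}^{2^*-2}\Big)\|U^\beta\|_{2^*}^2\le C\int U^{2^*}.$$
By (g\*), the bracket has a uniform positive lower bound. Hence $-\Delta U\le CU^{2^*-2}\,U$ with a potential bounded in $L^{\beta N/2}$. The local boundedness estimate for subsolutions now bounds $U$.

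Let $N=2$. By (2.2), $R_U\le C$. The Moser–Trudinger inequality for $U-\delta$ on $B_{R_U}$ bounds $e^{\mu U^2}$ in $L^q(B_{R_U})$ for some $q>1$. Since $-\Delta U\le Ce^{\mu U^2}$, this bounds $U$. ∎

Fix $\Theta$ strictly above this bound. If Theorem 1.2 holds for $g_\Theta$, with $\mathcal S$ its set of ground states, then $\|u_k\|_\infty<\Theta$ for large $k$. So it also holds for $g$. **From now on $g$ is bounded and satisfies (g1) and (g3).**

By (2.2) there is $R_0$ with $U(R_0)<\delta$ for all $U\in\mathcal S$. By (2.1), the Harnack inequality and gradient estimates, there are $0<\kappa_1\le\kappa_2$ with
$$-U'\le\kappa_2U\ \text{ on }[0,\infty),\qquad -U'\ge\kappa_1U\ \text{ on }[R_0,\infty). \tag{2.3}$$
Thus $\mathcal S$ has uniform exponential decay, is bounded in $H^2\cap L^\infty$, and is compact in $H^1$. Also, by (2.1),
$$U'^2=2W(U)\,(1+O(1/r))\qquad(r\ge R_0). \tag{2.4}$$

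Fix $Q\in\mathcal S$. On $[R_0,\infty)$ the function
$$a=-Q''/Q'=W'(Q)/|Q'|+(N-1)/r$$
lies between positive constants $a_-$ and $a_+$. If $u$ solves $-\Delta u=g(u)$ in an open set where $0<u<Q(R_0)$, then $v=Q^{-1}(u)$ satisfies
$$\mathcal Lv:=\Delta v-\frac{N-1}{v}-a(v)\big(|\nabla v|^2-1\big)=0. \tag{2.5}$$

**Lemma 2.2.** *There are uniformly bounded numbers $c(U)$ such that $Q^{-1}(U(r))=r+c(U)+O(r^{-1}\log r)$ as $r\to\infty$, uniformly in $U\in\mathcal S$.*

*Proof.* Let $v=Q^{-1}(U)$. By (2.3), $v\asymp r$. By (2.4), $z:=v'-1=O(1/r)$, so $v=r+O(\log r)$. Now (2.5) reads
$$z'=a(v)(2+z)z+O(r^{-2}\log r).$$
Since $z$ is bounded, integration from infinity gives $z=O(r^{-2}\log r)$. ∎

**Lemma 2.3.**

(a) *For each $\varepsilon>0$, $I(v)\ge c_*-\varepsilon|P(v)|$ in a neighbourhood of $\mathcal S$.*

(b) *If $v$ lies in a fixed bounded subset of $H^1$ and is supported in $B_L$, $L\ge1$, then $|P(v)|\le CL\|I'(v)\|$.*

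(c) *Every neighbourhood of $Q$ contains a continuous path $\gamma:[-1,1]\to H^1$ of radial functions with $I(\gamma(t))\le c_*$, $I(\gamma(\pm1))<c_*$ and $P(\gamma(-1))P(\gamma(1))<0$. These functions and their gradients decay exponentially, uniformly in $t$.*

*Proof.* (a) On $\mathcal S$ we have $P'(U)U=-2Nc_*$ and $I'(U)=0$. So for $v$ near $\mathcal S$ there is $t$ with $P(tv)=0$ and $|t-1|\le C|P(v)|$. Then $I(tv)\ge c_*$, and $I'$ is as small as we wish between $v$ and $tv$.

(b) Let $\tilde v=(1-\Delta)^{-1}(v+g(v))$. Then $\|\tilde v\|_{H^2}\le C$ and $\|v-\tilde v\|=\|I'(v)\|=:\tau$. Take a smooth compactly supported field $X$ with $X(x)=x$ on $B_L$, $|X|\le 2L$ and $|DX|\le C$. The function $\varphi=X\cdot\nabla\tilde v$ has $\|\varphi\|\le CL$. Integrating by parts,
$$\begin{aligned}I'(v)\varphi&=\int\nabla\tilde v\cdot\nabla\varphi-\int g(v)\,X\cdot\nabla v+O(L\tau)\\&=\int\Big(DX\,\nabla\tilde v\cdot\nabla\tilde v-\tfrac12\operatorname{div}X\,|\nabla\tilde v|^2\Big)+N\int G(v)+O(L\tau)\\&=-P(v)+O(L\tau).\end{aligned}$$

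(c) For $N\ge3$ use $Q(\cdot/t)$ with $t$ near $1$. For $N=2$ we have $\int G(tQ)=2c_*(t-1)+o(t-1)$. Use $tQ(\cdot/\lambda(t))$, where
$$\lambda(t)^2=\frac{(t^2-1)c_*+(t-1)^2}{\int G(tQ)},\qquad\lambda(1)=1.$$
Its energy is $c_*-(t-1)^2$, and $P$ changes sign at $t=1$. In both cases, reparametrize. ∎

For a compact set $K$ and $u\in H^1$, put
$$\zeta_t=\min\{1,(\operatorname{dist}(\cdot,K)-t)_+\},\qquad \mathcal E(t)=\int_{\operatorname{dist}(x,K)>t}\big(|\nabla u|^2+u^2\big).$$

**Lemma 2.4.** *There are $d_1,c,C>0$, independent of $K$, such that the following holds whenever $\sup_z\|u\|_{H^1(B(z,1)\setminus K)}\le d_1$.*

(a) *$I(\zeta_tu)\ge c\,\mathcal E(t+1)$ for $t\ge0$.*

(b) *If $|I'(u)\varphi|\le\tau\|\varphi\|$ for all $\varphi$ vanishing on $K$, then $\mathcal E(t)\le C(\tau^2+e^{-ct}\mathcal E(0))$.*

(c) *Let $(u_j)$ be a bounded sequence of such functions, with $K$ fixed. If $I'(u_j)$ converges in $H^{-1}$ to a smooth function supported in $K$, then $(u_j)$ has a convergent subsequence.*

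*Proof.* Fix a subcritical $q>2$. We have $g(s)s\le-m_1s^2+C|s|^q$, and the same bound for $2G(s)$. Summing local Sobolev inequalities gives
$$\int|v|^q\le C\sup_z\|v\|_{H^1(B(z,1))}^{q-2}\|v\|^2.$$
So for $d_1$ small, $v=\zeta_tu$ satisfies $I(v)\ge c\|v\|^2$ and $I'(v)v\ge c\|v\|^2$. This proves (a).

Next, $|I'(u)v-I'(v)v|\le C(\mathcal E(t)-\mathcal E(t+1))$. Hence $\mathcal E(t+1)\le C(\tau^2+\mathcal E(t)-\mathcal E(t+1))$, and iteration gives (b).

In (c), part (b) and Rellich's theorem give a subsequence converging in $L^2$. It converges in $H^1$ because $u_j=(1-\Delta)^{-1}(u_j+g(u_j)+I'(u_j))$. ∎

## 3. The force between two bumps

In this section we consider a sequence of data $(\ell,Z,\sigma,u)$ and suppress its index. The set $Z\subset\mathbb R^N$ is finite, with mutual distances at least $\ell\to\infty$. Each $p\in Z$ has a sign $\sigma_p$ and a closed Voronoi cell $V_p$. We assume:

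**(H)** The function $u\in H^2\cap C^1$ tends to $0$ at infinity and solves $-\Delta u=g(u)$ outside the *cores* $\overline B(p,R_0)$. There are $U_p\in\mathcal S$ with $\max_p\sup_{V_p}|u-\sigma_pU_p(\cdot-p)|\to0$.

All statements below hold far enough along the sequence. Define the stress tensor and the forces by
$$\Sigma=\big(\tfrac12|\nabla u|^2+W(u)\big)\mathrm{Id}-\nabla u\otimes\nabla u,\qquad F_{pq}=\int_{V_p\cap V_q}\Sigma\,\frac{q-p}{|q-p|}\,dS.$$
Then $F_{qp}=-F_{pq}$ and $\operatorname{div}\Sigma=-(\Delta u+g(u))\nabla u$.

Put $\Psi(d)=Q(d/2)^2$. For $d\ge2R_0$ and $t\ge0$,
$$e^{-\kappa_2t}\le\Psi(d+t)/\Psi(d)\le e^{-\kappa_1t}. \tag{3.1}$$

**Proposition 3.1.** *Assume (H). For distinct $p,q\in Z$ write $q-p=d\,\mathbf e$ with $d=|q-p|$. Uniformly in $p,q$:*

(a) *$|F_{pq}|\le d^C\Psi(d)$.*

(b) *If $d\le1.01\ell$, then $\sigma_p\sigma_q\,F_{pq}\cdot\mathbf e=e^{o(\ell)}\Psi(d)$. In particular this quantity is positive.*

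(c) *If $d\le1.01\ell$ and $\sigma_p\neq\sigma_q$, then $F_{pq}=-|F_{pq}|(\mathbf e+o(1))$.*

*Proof.* Write $r_p=|x-p|$, $c_p=c(U_p)$ and $\beta=a_-/2$. Fix a large constant $K_0\ge1$. Given $\varepsilon\in(0,1]$, take $R$ so large that
$$\psi(r)=K_0(3R^{-1/2}-2r^{-1/2})\in[R^{-1/2},\varepsilon]\qquad\text{for }r\ge R.$$
We enlarge $R$ when needed, independently of the index of the sequence. Note that $\psi'=K_0r^{-3/2}$ and $\psi''<0$.

**Step 1: upper bound.** Let $\sigma=\pm1$, and let $\emptyset\ne Z'\subset Z$ contain all points of sign $\sigma$. We claim that
$$\sigma u\le Q(s-\varepsilon)\ \text{ on }\{s>R\},\qquad\text{where } e^{-\beta s}=\sum_{p\in Z'}e^{-\beta(r_p+c_p)}. \tag{3.2}$$

First add a term $e^{-\beta s_0}$ to the sum, so that $s$ is bounded above. We let $s_0\to\infty$ at the end. The weights $\pi_p=e^{-\beta(r_p+c_p-s)}$ and $\pi_\infty=e^{-\beta(s_0-s)}$ sum to $1$. We have $|\nabla s|\le1$, and on $\{s\ge R\}$
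$$\begin{aligned}\Delta s&=\sum_p\pi_p\frac{N-1}{r_p}+\beta\pi_\infty-\beta(1-|\nabla s|^2)\\&\ge\frac{N-1}s-Cs^{-3/2}-\beta(1-|\nabla s|^2).\end{aligned}$$
Here we used that the points with $r_p>s+\sqrt s$ have total weight at most $Cs^Ne^{-\beta\sqrt s}$.

For $\theta\in[0,1]$ let
$$f(s)=f_\theta(s)=\theta(R-\psi(R))+(1-\theta)(s-\psi(s)).$$
Then $f''\ge0$ and $0\le f'\le1$. With $m=1-f'$, we have
$$m\ge\max\{\theta,K_0s^{-3/2}\},\qquad 1/f-1/s\le C\theta/R+Cs^{-2}.$$
Since $a\ge2\beta$ and $1-f'^2|\nabla s|^2\ge\max\{m,1-|\nabla s|^2\}$, it follows that
$$\mathcal L(f_\theta(s))\ge(\beta-C/R)\,m-Cs^{-3/2}>0, \tag{3.3}$$
if $K_0$, and then $R$, are large.

By (H) and Lemma 2.2, $\sigma u<Q(R-\psi(R))$ on $\{s\ge R\}$. So the inequality $\sigma u<Q(f_\theta(s))$ holds on $\{s\geq R\}$ for $\theta=1$. For every $\theta$ it holds on $\{s=R\}$ and near infinity.

Decrease $\theta$. A first contact point would be interior. It would lie outside the cores, because $\sigma u<0$ on cores of the opposite sign. At that point $Q^{-1}(\sigma u)-f_\theta(s)$ would have a local minimum equal to $0$, contradicting (2.5) and (3.3). So we reach $\theta=0$, and (3.2) follows.

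Let $\varrho'=\operatorname{dist}(x,Z')$. Counting points of an $\ell$-separated set gives $s\ge\varrho'-C\log(2+\varrho'/\ell)$. Hence
$$\sigma u\le C(2+\varrho'/\ell)^C\,Q(\varrho'). \tag{3.4}$$
With $Z'=Z$, this bounds $|u|$, and also $|\nabla u|$ away from the cores. On $V_p\cap V_q$ we have $\varrho'=(d^2/4+|y|^2)^{1/2}$, where $y$ is the displacement from the midpoint of $p$ and $q$. Integrating in $y$ proves (a).

From now on let $d\le1.01\ell$. Normalize so that $p=0$, $\sigma_p=1$, and $\mathbf e$ is the first coordinate vector. Write $r=|x|$. Consider the increasing family of balls
$$B^\rho=B(\rho\mathbf e/4,\rho),\qquad 0<\rho\le0.4d.$$
If $q'\in Z\setminus\{p,q\}$, then $2q\cdot q'\le|q'|^2+d^2-\ell^2$. So for $x\in\overline{B^{0.4d}}$,
$$|x-q'|^2-|x|^2\ge|q'|^2-0.2\,q\cdot q'-0.8d|q'|\ge0.08|q'|^2 .$$
Therefore $\overline{B^{0.4d}}\subset V_p$, and
$$|x-q'|\ge|x|+c\ell\qquad\text{on }\overline{B^{0.4d}}. \tag{3.5}$$

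**Step 2: lower bound.** We claim that if $\rho>4R$ and $u>0$ in $B^\rho$, then
$$u\ge Q\Big(r+c_p+\varepsilon+\frac{C}{\operatorname{dist}(x,\partial B^\rho)}\Big)\qquad\text{in }B^\rho\setminus B_R, \tag{3.6}$$
with $C$ independent of $\varepsilon$. By approximation with smaller balls we may assume $u>0$ on $\overline{B^\rho}$. Put
$$z=\frac{\rho\mathbf e}4,\qquad t=\frac{\rho^2-|x-z|^2}{2\rho},\qquad h=\frac{K_1}t,\qquad K_1=\frac{16}{a_-^2}.$$
For $\theta\ge0$ let
$$v_\theta=r+c_p+\psi(r)+\theta(r-R)+h,\qquad m=\theta+\psi'(r).$$
Then
$$\Delta v_\theta-\frac{N-1}{v_\theta}\le\Delta h+C\Big(\frac mr+\frac{1+h}{r^2}\Big),$$
$$|\nabla v_\theta|^2-1\ge2m+2(1+m)\partial_rh+|\nabla h|^2.$$

Where $|x-z|\le\rho/2$, we have $h\le C$ and $|\nabla h|+|\Delta h|\le Cr^{-2}$. Since $m\ge r^{-3/2}$, we get $\mathcal Lv_\theta<0$ there.

Where $|x-z|\ge\rho/2$, we have $r\ge\rho/4$ and $(x-z)\cdot x/r\ge\rho/4$. Thus
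$$2\partial_rh+|\nabla h|^2\ge\frac{K_1}{2t^2}+\frac{K_1^2}{4t^4},\qquad \Delta h+\frac{Ch}{r^2}\le\frac{2K_1}{t^3}+\frac{CK_1}{\rho t^2}.$$
The choice of $K_1$ gives $a_-\big(\frac{K_1}{4t^2}+\frac{K_1^2}{4t^4}\big)\ge\frac{2K_1}{t^3}$. So $\mathcal Lv_\theta<0$ there too.

The inequality $u>Q(v_\theta)$ holds for all $\theta$ on $\partial B_R$, by (H) and Lemma 2.2. It holds near $\partial B^\rho$, where $h\to\infty$. For large $\theta$ it holds in all of $B^\rho\setminus B_R$. Decreasing $\theta$ to $0$ as in Step 1 proves (3.6).

**Step 3: positivity almost up to the midpoint.** Let $\rho_*$ be the largest $\rho\le0.4d$ such that $u>0$ in $B^\rho$. By (H), $\rho_*\to\infty$. We claim that
$$\rho_*\ge0.4d-C. \tag{3.7}$$

If $\rho_*<0.4d$, then $u(x_0)=0$ for some $x_0\in\partial B^{\rho_*}$. By (3.6) with $\varepsilon=1$, $\sup_{B(x_0,1)}u\ge cQ(|x_0|)$. By (3.4),
$$\omega:=\sup_{B(x_0,3)}u^-\le CQ\big(\operatorname{dist}(x_0,Z\setminus\{p\})\big).$$
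Since $|\Delta u|\le C|u|$ in $B(x_0,3)$, the inhomogeneous Harnack inequality for $u+\omega$ gives $\sup_{B(x_0,1)}u\le C\omega$. Hence $\operatorname{dist}(x_0,Z\setminus\{p\})\le|x_0|+C$.

By (3.5) this distance is attained at $q$. Now (3.7) follows from $|x_0-q|^2-|x_0|^2\ge d(d-5\rho_*/2)$.

Steps 2 and 3 apply equally to $\sigma_qu$, with $p$ and $q$ exchanged.

**Step 4: limits at the bisector.** Fix $Y\ge1$. Take any sequence $x_*=d\mathbf e/2+y$ with $y\perp\mathbf e$ and $|y|\le Y\sqrt\ell$. Put $\varrho=|x_*|$ and
$$\tilde u(\xi)=\frac{u(x_*+\xi)}{Q(\varrho)},\qquad \tilde Q(t)=\frac{Q(\varrho+t)}{Q(\varrho)},\qquad \tilde W(s)=\frac{W(Q(\varrho)s)}{Q(\varrho)^2}.$$
Along a subsequence, $\tilde u\to u_\infty$ and $\tilde Q\to Q_\infty$ in $C^1_{\rm loc}$, $\tilde W\to W_\infty$ locally uniformly, $c_p\to c_-$ and $c_q\to c_+$. The tensors $\Sigma(x_*+\cdot)/Q(\varrho)^2$ converge locally uniformly to the tensor $\Sigma_\infty$ built from $u_\infty$ and $W_\infty$.

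The function $W_\infty$ is even, and $m_1s^2\le2W_\infty(s)\le m_2s^2$. By (2.4), $Q_\infty'=-\sqrt{2W_\infty(Q_\infty)}$. So $Q_\infty$ is a decreasing diffeomorphism from $\mathbb R$ onto $(0,\infty)$, with $Q_\infty(0)=1$.

For bounded $\xi$, the distances from $x_*+\xi$ to $p$ and $q$ are $\varrho+\xi_1+o(1)$ and $\varrho-\xi_1+o(1)$. All other points of $Z$ are at distance at least $0.8\ell$, while $\varrho\le0.51\ell$. By (3.7), if $\xi_1<-C_Y$, then $x_*+\xi$ lies in $B^{\rho_*}$ at distance at least $|\xi_1|-C_Y$ from its boundary.

Put $v=Q_\infty^{-1}(|u_\infty|)$, with $v=+\infty$ at zeros of $u_\infty$. Since $\varepsilon$ is arbitrary, (3.2) and (3.6) give
$$\begin{aligned}v&\ge-\tfrac1\beta\log\big(e^{-\beta(c_-+\xi_1)}+e^{-\beta(c_+-\xi_1)}\big)&&\text{everywhere},\\ v&\le c_\pm-|\xi_1|+\frac C{|\xi_1|-C_Y}&&\text{for }\pm\xi_1>C_Y.\end{aligned} \tag{3.8}$$
Moreover, $u_\infty$ has sign $\sigma_p$ for $\xi_1<-C_Y$ and sign $\sigma_q$ for $\xi_1>C_Y$. By (3.8), $v+|\xi_1|\to c_\pm$ uniformly as $\xi_1\to\pm\infty$.

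We will use the following maximum principle.

**(MP)** *Let $z\in W^{2,q}_{\rm loc}(\mathbb R^N)$ for all $q<\infty$, with $z$ and $\nabla z$ bounded on each slab $|\xi_1|\le T$. Suppose $|\Delta z|\le C|\nabla z|(1+|\nabla z|)$, and $\limsup_{|\xi_1|\to\infty}z\le0$ uniformly. Then $z\le0$.*

Indeed, otherwise a limit of translates of $z$ orthogonal to $\mathbf e$ attains a positive maximum. It is constant by the strong maximum principle, which contradicts the condition at infinity.

**Step 5: opposite signs.** For $E>0$ let $\Gamma_E(s)=\int_0^s(2W_\infty+2E)^{-1/2}$. The limit
$$\lim_{s\to+\infty}\big(\Gamma_E(s)+Q_\infty^{-1}(s)\big)=\Gamma_E(1)+\int_1^\infty\Big(\frac1{\sqrt{2W_\infty+2E}}-\frac1{\sqrt{2W_\infty}}\Big)$$
is continuous in $E$. It tends to $+\infty$ as $E\to0$ and to $-\infty$ as $E\to\infty$. Choose $E$ so that it equals $(c_++c_-)/2$. By (3.8), $\Gamma_E(u_\infty)+\xi_1$ then tends uniformly to $(c_+-c_-)/2$ at both ends.

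Before passing to the limit, $\tilde z=\int_0^{\tilde u}(2\tilde W+2E)^{-1/2}$ satisfies
$$\Delta\tilde z=\frac{\tilde W'(\tilde u)}{\sqrt{2\tilde W(\tilde u)+2E}}\,\big(1-|\nabla\tilde z|^2\big).$$
The coefficient is bounded by $m_2/\sqrt{m_1}$ in absolute value. So (MP) applies to $\pm\big(\Gamma_E(u_\infty)+\xi_1-\frac{c_+-c_-}2\big)$, and this function vanishes. Thus $u_\infty$ depends only on $\xi_1$, and $|\nabla u_\infty|^2=2W_\infty(u_\infty)+2E$. Therefore
$$\Sigma_\infty\mathbf e=-E\,\mathbf e,\qquad E>0. \tag{3.9}$$

**Step 6: equal signs.** Now $u_\infty\ge0$ by (3.4). (If $Z$ has no negative points, then $u\ge0$ by (H) and the maximum principle.) Since $|\Delta u_\infty|\le m_2u_\infty$, the Harnack inequality shows that $u_\infty>0$ and that $\nabla v$ is bounded. From (2.5),
$$|\Delta v|\le a_+\big||\nabla v|^2-1\big|. \tag{3.10}$$
By (3.8) and (MP), $v\le\min\{c_-+\xi_1,\ c_+-\xi_1\}$.

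We show that $|\nabla v|\le1$. This is a form of Modica's estimate [19], and we prove it by the two-point method (compare [23]). Let $K_2=4a_+$ and $0<\epsilon\le1/K_2$. Put
$$f(t)=t+\epsilon(1-e^{-K_2t}),\qquad \Phi(\xi,\bar\xi)=v(\xi)-v(\bar\xi)-f(|\xi-\bar\xi|).$$

Suppose $\sup\Phi>0$. The upper bound for $v$ and (3.8) show that $\limsup\Phi\le0$ as $|\bar\xi_1|\to\infty$, uniformly in the other variables. So $\bar\xi_1$, and then $|\xi-\bar\xi|$, are bounded along a maximizing sequence. After replacing $v$ by a limit of translates, which still satisfies (3.10), the supremum is attained at some $\xi\ne\bar\xi$.

At both points $|\nabla v|=f'\in(1,2]$. Let $\mathbf n$ be the direction of $\xi-\bar\xi$, and let $(\mathbf t_i)$ be an orthonormal basis of $\mathbf n^\perp$. The sum of the second derivatives of $\Phi$ in the directions $(\mathbf n,0)$, $(0,\mathbf n)$ and $(\mathbf t_i,\mathbf t_i)$ is $\Delta v(\xi)-\Delta v(\bar\xi)-2f''$. Bony's principle and (3.10) give
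$$2K_2(f'-1)=-2f''\le2a_+(f'^2-1)\le6a_+(f'-1),$$
a contradiction. Letting $\epsilon\to0$ proves $|\nabla v|\le1$. Consequently
$$\mathbf e\cdot\Sigma_\infty\mathbf e\ge W_\infty(u_\infty)\big(1-(\partial_1v)^2\big)\ge0. \tag{3.11}$$

For $Y=1$, (3.8) provides a $T$, the same for all limits, with $v(\pm T\mathbf e)<v(0)$. Then $\partial_1v$ vanishes somewhere on the segment $[-T\mathbf e,T\mathbf e]$. So the left side of (3.11) has positive integral over this segment.

**Step 7: integration.** Fix this $T$. Put $\varrho(y)=(d^2/4+|y|^2)^{1/2}$. The face $V_p\cap V_q$ contains the disc $|y|\le\ell/10$ around the midpoint. On this disc,
$$e^{-C|y|^2/\ell}\le Q(\varrho(y))^2/\Psi(d)\le e^{-c|y|^2/\ell}.$$
So $J:=\int_{|y|\le\ell/10}Q(\varrho)^2dy\asymp\ell^{(N-1)/2}\Psi(d)$. The fraction of $J$ coming from $|y|>Y\sqrt\ell$ tends to $0$ uniformly as $Y\to\infty$.

Apply the divergence theorem in cylinders over this disc. By (3.4), their lateral boundaries and the rest of the face contribute $o(J)$. Hence
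$$F_{pq}=\int_{|y|\le\ell/10}Q(\varrho)^2\,\mathbf m(y)\,dy+o(J),$$
where
$$\mathbf m(y)=\frac1{2T\,Q(\varrho)^2}\int_{-T}^T\Sigma\big((\tfrac d2+t)\mathbf e+y\big)\mathbf e\,dt,\qquad |\mathbf m|\le C.$$
Steps 5 and 6 apply to every sequence of pairs and base points. They show that
$$\liminf\ \inf_{|y|\le Y\sqrt\ell}\ \sigma_p\sigma_q\,\mathbf m(y)\cdot\mathbf e$$
is nonnegative for every $Y$ and positive for $Y=1$. Thus $\sigma_p\sigma_qF_{pq}\cdot\mathbf e\asymp J$, which proves (b).

For opposite signs, (3.9) shows that the part of $\mathbf m$ orthogonal to $\mathbf e$ tends to $0$ uniformly on $|y|\le Y\sqrt\ell$. This proves (c). ∎

## 4. The configuration

Let $\Lambda=2+8\kappa_2/\kappa_1$. Fix $\eta>0$ with $\Lambda\eta\le10^{-3}$. Two further smallness conditions on $\eta$, depending only on $g$ and $N$, appear in (4.3) and (5.1). For a large integer $k$ put
$$A=\frac{\log k}{4\kappa_2},\qquad A'=(1-2\eta)A,\qquad L=\frac A\eta,\qquad n=\Big\lfloor\frac{(1-2\eta)k}{2\pi}\Big\rfloor .$$

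Let $\Omega\subset\mathbb R^{n+2}$ be the box of all $\mathbf y=(\ell,b,y_1,\dots,y_n)$ with
$$L\le\ell\le\Lambda L,\qquad|b|\le A,\qquad -A\le y_i\le\begin{cases}\Lambda A,&i\le k/L,\\ A,&i>k/L.\end{cases}$$
Define radii by the linear isomorphism
$$r_i=\Big(\frac k{2\pi}+i\Big)\ell-\sum_{j>i}y_j\quad(0\le i\le n),\qquad r_*=r_n+b.$$
Write $\mathbf e(\alpha)=(\cos\alpha,\sin\alpha,0,\dots,0)$. The set $Z(\mathbf y)$ consists of

* the positive points $r_i\,\mathbf e(2\pi j/k)$, for $0\le i\le n$ and $0\le j<k$;
* the negative points $r_*\,\mathbf e((2j+1)\pi/k)$, for $0\le j<k$.

It has $M=k(n+2)\le k^2$ points, and it is invariant under $\mathcal G=D_k\times O(N-2)$. We distinguish three kinds of *bonds*.

* *Spoke bonds* join consecutive positive points on a ray. Their lengths are $r_i-r_{i-1}=\ell+y_i$.
* *Hoop bonds* join adjacent positive points of radius $r_i$. Their lengths are $h_i=2r_i\sin(\pi/k)$.
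* *Rim bonds* join each negative point to the two nearest positive points of radius $r_n$. Their common length is $D$.

We have $h_0=\ell-\frac{2\pi}k\sum_j y_j+o(1)$ and $0<h_i-h_{i-1}\le CL/k$. Therefore
$$h_i\ge\ell-A'-O(1)\ \text{ for all }i,\qquad h_i\le\ell+A'+O(1)\ \text{ for }i\le k/L. \tag{4.1}$$
Since $\pi r_n/k=(1-\eta)\ell+o(1)$, we also have
$$|D-(1-\eta)\ell|\le A+o(1). \tag{4.2}$$

So all bonds have length at least $(1-3\eta)\ell$. Spoke bonds, rim bonds, and hoop bonds with $i\le k/L$ have length at most $1.005\ell$. Any two points not joined by a bond are at distance at least $1.1\ell$. This follows from
$$|r\mathbf e(\alpha)-r'\mathbf e(\alpha')|^2=(r-r')^2+4rr'\sin^2\tfrac{\alpha-\alpha'}2.$$

Now let $k\to\infty$, and let $u$ be $\mathcal G$-invariant and satisfy (H) for $Z(\mathbf y)$, with separation $(1-3\eta)\ell$. A variation $\dot{\mathbf y}$ gives each point a radial velocity $\dot p$. Define $\mathcal F\in\mathbb R^{n+2}$ by
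$$\mathcal F\cdot\dot{\mathbf y}=\sum_{\{p,q\}}F_{pq}\cdot(\dot q-\dot p).$$

**Lemma 4.1.** *For large $k$, if a coordinate of $\mathbf y\in\Omega$ is within $3$ of its lower bound, the corresponding component of $\mathcal F$ is positive. If it is within $3$ of its upper bound, that component is negative.*

*Proof.* Write $X\lesssim X'$ for $X\le k^{o(1)}X'$, and $\approx$ for the two-sided relation. Since $\eta$ is fixed, $e^{o(\ell)}=k^{o(1)}$.

Let $T_i$, $H_j$, $B$ be the values of $\sigma_p\sigma_qF_{pq}\cdot\mathbf e$ on spoke, hoop and rim bonds. Set $H_j=0$ instead if $h_j>1.005\ell$. By Proposition 3.1 and (4.1),
$$T_i\approx\Psi(\ell+y_i),\qquad B\approx\Psi(D),\qquad 0\le H_j\lesssim\Psi(\ell-A'),$$
and $H_j\gtrsim\Psi(\ell+A')$ for $j\le k/L$.

There are at most $k^4$ pairs. For a unit variation of one coordinate, relative speeds are at most $k$. So pairs at distance greater than $1.005\ell$ contribute to each component of $\mathcal F/k$ an error $\mathcal R$ with
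$$|\mathcal R|\le k^5e^{-0.005\kappa_1L}\,\Psi(\ell)\le k^{-2}\Psi(\ell), \tag{4.3}$$
provided $\eta$ is small.

For the rim bond $p=r_n\mathbf e(0)$, $q=r_*\mathbf e(\pi/k)$, direct computation gives
$$\partial_bD=\frac{b+o(1)}D,\qquad \partial_\ell D=\frac{(1-\eta)^2\ell}D+o(1).$$
In both variations $|\dot q-\dot p|\le1$. For spoke and hoop bonds, $\dot q-\dot p$ is parallel to the bond. Using Proposition 3.1(c) on the rim, we obtain
$$\begin{aligned}\mathcal F_{y_i}/k&=T_i-2\sin(\pi/k)\sum_{j<i}H_j+\mathcal R,\\ \mathcal F_b/k&=-2B\,(b/D+o(1))+\mathcal R,\\ \mathcal F_\ell/k&=\sum_iT_i+\sum_j\alpha_jH_j-2\alpha B+\mathcal R,\end{aligned}$$
where $\alpha_j,\alpha\in[\frac12,2]$.

We check the faces using (3.1) and $e^{\kappa_2A}=k^{1/4}$. In each case the dominant term is $\gtrsim k^{-1}\Psi(\ell+A)\ge k^{-5/4}\Psi(\ell)$, so $\mathcal R$ is negligible.

1. *$y_i\le-A+3$.* Here $T_i\approx\Psi(\ell-A)$. The hoop term is $\lesssim\Psi(\ell-A')$, which is smaller by a positive power of $k$. So $\mathcal F_{y_i}>0$.
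2. *$i>k/L$ and $y_i\ge A-3$.* Here $T_i\approx\Psi(\ell+A)$. The hoop term is $\gtrsim L^{-1}\Psi(\ell+A')$, which is larger by a positive power of $k$. So $\mathcal F_{y_i}<0$.
3. *$i\le k/L$ and $y_i\ge\Lambda A-3$.* Here $T_i\lesssim k^{-2}\Psi(\ell+A)$. The hoop term with $j=0$ is $\gtrsim k^{-1}\Psi(\ell+A)$. So $\mathcal F_{y_i}<0$.
4. *$|b|\ge A-3$.* Here $|b|/D\ge\eta/(2\Lambda)$ and $B\gtrsim\Psi(\ell)$. So $\mathcal F_b$ has the sign of $-b$.
5. *$\ell\le L+3$.* By (4.2), $D\ge\ell-2A-O(1)$, so $B\lesssim k^{3/4}\Psi(\ell+A)$. Since $\sum T_i\gtrsim k\Psi(\ell+A)$, we get $\mathcal F_\ell>0$.
6. *$\ell\ge\Lambda L-3$.* By (4.2), $D\le\ell-(\Lambda-1)A+O(1)$, so $B\gtrsim k^2\Psi(\ell-A)$. The positive terms are $\lesssim k\Psi(\ell-A)$. So $\mathcal F_\ell<0$. ∎

## 5. Existence of a critical point

### 5.1. A neighbourhood of the glued ground states

Let $\mathcal H$ be the space of $\mathcal G$-invariant functions in $H^1$. For $u\in\mathcal H$ the gradient of $I$ lies in $\mathcal H$. So $I'(u)$ has the same norm on $\mathcal H$ as on $H^1$.

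Fix a smooth radial $\phi$ with support $\overline B_{R_0}$ and $\phi'<0$ on $(0,R_0)$. Uniformly for $U\in\mathcal S$,
$$D^2(\phi*U)(0)=-\frac1N\Big(\int\nabla\phi\cdot\nabla U\Big)\mathrm{Id}\le-c\,\mathrm{Id}.$$
We choose $d_0>0$, depending only on $g$ and $N$, small enough for the uses of Lemmas 2.3(a) and 2.4 below. We also require that every $v$ with $\operatorname{dist}(v,\mathcal S)\le2d_0$ satisfies $D^2(\phi*v)(0)\le-\frac c2\mathrm{Id}$ and the following:

**(C)** If $I'(v)=0$, $I(v)=c_*$ and $\nabla(\phi*v)(0)=0$, then $v\in\mathcal S$.

To see that (C) holds, write $v=\pm U(\cdot-z)$. For $d_0$ small, the sign is $+$ and $z$ is small, by compactness. Then $z=0$, because $0$ is a uniformly nondegenerate critical point of $\phi*U$.

Fix a path $\gamma$ as in Lemma 2.3(c), within $d_0/8$ of $Q$. Put $R=\lfloor L/10\rfloor$ and $\tau=k^{-3}$. Since $L=\log k/(4\kappa_2\eta)$, we can take $\eta$ so small that
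$$k^2e^{-cR}=o(\tau^2) \tag{5.1}$$
for each of the finitely many decay rates $c$ below. These rates do not depend on $\eta$.

Let $\chi$ be a smooth radial cutoff, equal to $1$ on $B_{2R}$ and supported in $B_{3R}$, with uniformly bounded derivatives. For $\mathbf y\in\Omega$, $u\in\mathcal H$ and $p\in Z(\mathbf y)$, set
$$u_p=\sigma_p\,\chi\,u(p+\cdot),\qquad u_{\rm out}=\Big(1-\sum_p\chi(\cdot-p)\Big)u,$$
$$\mathcal D(\mathbf y,u)=\max\Big\{\max_p\operatorname{dist}(u_p,\mathcal S),\ \|u_{\rm out}\|\Big\}.$$
Let $\partial_p$ denote the derivative in the direction $p/|p|$, which does not depend on $\mathbf y$. By symmetry, $\nabla(\phi*u)(p)$ is parallel to $p$. Define the closed set
$$\mathcal N=\big\{(\mathbf y,u)\in\Omega\times\mathcal H:\ \mathcal D\le d_0,\ \ I(u)\le Mc_*+\tau^2,\ \ \partial_p(\phi*u)(p)=0\ \ \forall p\big\}.$$
On $\mathcal N$ we have $\|u\|\le Ck$. For large $k$, Lemma 2.4 applies with $K=\bigcup_p\overline B(p,R)$. We use its notation $\zeta_t$ and $\mathcal E(t)$.

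**Lemma 5.1.** *For large $k$, if $(\mathbf y,u)\in\mathcal N$ and $P(u_p)=0$ for all $p$, then $I(u)\ge Mc_*-\tau^2$.*

*Proof.* For an integer $0\le t\le R-1$, write $(1-\zeta_t)u=\sum_p\sigma_pv_p(\cdot-p)$, with $v_p$ supported in $\overline B_{2R}$. Then $\operatorname{dist}(v_p,\mathcal S)\le Cd_0$, and $v_p=u_p$ on $B_{R+t}$. Hence $\sum_p|P(v_p)|\le C\mathcal E(t)$. Also
$$I(u)\ge\sum_pI(v_p)+I(\zeta_tu)-C\big(\mathcal E(t)-\mathcal E(t+1)\big).$$
Lemma 2.4(a) and Lemma 2.3(a), with a small fixed $\varepsilon$, give
$$I(u)-Mc_*\ge c\,\mathcal E(t+1)-C\big(\mathcal E(t)-\mathcal E(t+1)\big).$$
If the right side is nonnegative for some $t$, we are done. Otherwise $\mathcal E(t+1)\le\frac C{C+c}\mathcal E(t)$ for all these $t$. Taking $t=R-1$ then gives $I(u)-Mc_*\ge-Ck^2e^{-c'R}$, and (5.1) applies. ∎

**Lemma 5.2.** *As $k\to\infty$, uniformly over $(\mathbf y,u)\in\mathcal N$ with $\|I'(u)\|\le2\tau$, we have $\mathcal D(\mathbf y,u)\to0$ and $I(u)-Mc_*\to0$.*

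*Proof.* Lemma 2.4(b) and (5.1) give $\mathcal E(R)\le C\tau^2$. Hence
$$\|u_{\rm out}\|\le C\tau,\qquad\|I'(u_p)\|\le C\tau,\qquad\Big|I(u)-\sum_pI(u_p)\Big|\le C\tau^2.$$
By Lemma 2.3(a) and (b), $I(u_p)\ge c_*-CL\tau$ for every $p$. Since $ML\tau\to0$, the upper bound on $I(u)$ gives $I(u)-Mc_*\to0$ and $\max_p|I(u_p)-c_*|\to0$.

Now apply Lemma 2.4(c), with $K$ a fixed large ball. Any sequence of functions $u_p$ with $k\to\infty$ has a subsequence converging to a solution of energy $c_*$. By (C), the limit belongs to $\mathcal S$. ∎

For $(\mathbf y,u)$ near $\mathcal N$, define a linear map $\mathcal A=\mathcal A(\mathbf y,u):\mathcal H\to\mathbb R^{n+2}$ as follows. The vector $\mathcal A\varphi$ is the variation $\dot{\mathbf y}$ under which each point $p$ has radial speed
$$-\frac{\partial_p(\phi*\varphi)(p)}{\partial_p^2(\phi*u)(p)}.$$
The map $\mathcal A$ is onto and depends smoothly on $(\mathbf y,u)$. Each component of $\mathcal A\varphi$ is bounded by $C_1\|\varphi\|$, with $C_1$ independent of $k$. This follows from the formulas $\ell=r_n/(\frac k{2\pi}+n)$, $y_i=r_i-r_{i-1}-\ell$ and $b=r_*-r_n$.

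Along a curve with $\dot{\mathbf y}=\mathcal A\dot u$, the quantities $\partial_p(\phi*u)(p)$ are constant. Along such a curve in $\mathcal N$ we also have, almost everywhere,
$$|\dot{\mathcal D}|\le Ck\|\dot u\|. \tag{5.2}$$
To see this, write $\operatorname{dist}(u_p,\mathcal S)=\inf_{U}\|\chi(\cdot-p)u-\sigma_pU(\cdot-p)\|$, and recall that $\mathcal S$ is bounded in $H^2$. The same formula shows that $\mathcal D$ is locally Lipschitz.

**Lemma 5.3.** *Let $k\to\infty$, $(\mathbf y,u)\in\mathcal N$ and $\|I'(u)\|\le2\tau$. Suppose $I'(u)=\lambda\cdot\mathcal A$ on $\mathcal H$ for some $\lambda\in\mathbb R^{n+2}$. Then (H) holds and $\lambda=\mathcal F$.*

*Proof.* By symmetry,
$$-\Delta u-g(u)=\sum_p\mu_p\,\partial_p\phi(\cdot-p)\quad\text{in }\mathbb R^N.$$
Testing with $\partial_p\phi(\cdot-p)$ gives $|\mu_p|\le C\tau$. So $u\in H^2$, and $u$ is bounded in $C^1(\mathbb R^N)$ uniformly in $k$. Since $\mathcal D\to0$, (H) follows.

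Given $\dot{\mathbf y}$, take a smooth, compactly supported, $\mathcal G$-equivariant field $X$ that equals $\dot p$ on the core at $p$, for every $p$. Then $\mathcal A(-X\cdot\nabla u)=\dot{\mathbf y}$. Since $\operatorname{div}\Sigma$ is supported in the cores,
$$\lambda\cdot\dot{\mathbf y}=-\int X\cdot\operatorname{div}\Sigma=-\sum_p\dot p\cdot\int_{V_p}\operatorname{div}\Sigma=-\sum_p\dot p\cdot\sum_{q\ne p}F_{pq}=\mathcal F\cdot\dot{\mathbf y}.$$
On unbounded cells the divergence theorem is justified by (3.4). ∎

### 5.2. The deformation

**Proposition 5.4.** *For every large $k$ there is $(\mathbf y,u)\in\mathcal N$ with $I'(u)=0$.*

*Proof.* Call $\xi\in\mathbb R^{n+2}$ *outward at* $\mathbf y$ if it has a positive component along the outer normal of every face of $\Omega$ at distance at most $3$ from $\mathbf y$. This is an open condition on $(\mathbf y,\xi)$.

Lemmas 4.1 and 5.3 hold along arbitrary sequences. So for all large $k$, every $\lambda$ as in Lemma 5.3 has $-\lambda$ outward. Fix such a $k$, and suppose that $\mathcal N$ contains no critical point.

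**Step 1: descent directions.** We claim that there is $\nu\in(0,\tau)$ with the following property. At each point of $\mathcal N$ with $\|I'(u)\|\le2\tau$, some $\varphi\in\mathcal H$ satisfies
$$\|\varphi\|\le1,\qquad I'(u)\varphi<-\nu,\qquad \mathcal A\varphi\text{ is outward}.$$

Suppose this fails at $(\mathbf y_j,u_j)$ for $\nu=1/j$. Then $I'(u_j)$ has norm at most $1/j$ on $\ker\mathcal A(\mathbf y_j,u_j)$, since otherwise a small perturbation of a kernel vector would work. Hence
$$I'(u_j)=\sum_{p\in Z(\mathbf y_j)}\mu_{p,j}\,\partial_p\phi(\cdot-p)+o(1)\quad\text{in }H^{-1},$$
with bounded coefficients. By Lemma 2.4(c), with $K$ a large ball, a subsequence converges to some $(\mathbf y,u)\in\mathcal N$. There $\|I'(u)\|\le2\tau$ and $I'(u)=\lambda\cdot\mathcal A$, with $\lambda\ne0$ by assumption.

Choose a unit vector $\varphi$ such that $\mathcal A\varphi$ is a positive multiple of $-\lambda$. Then $I'(u)\varphi<0$ and $\mathcal A\varphi$ is outward. This $\varphi$ works at $(\mathbf y_j,u_j)$ for large $j$, a contradiction.

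**Step 2: the flow.** At the points treated in Step 1 we have $\mathcal D<d_0/2$, by Lemma 5.2. At every other point of $\mathcal N$, choose a unit vector $\varphi$ with $I'(u)\varphi<-2\tau$. In both cases, the constant vector $V=\varphi$ satisfies the following near the point:

1. $\|V\|\le1$ and $I'(u)V\le-\nu$.
2. $I'(u)V\le-\tau$ if $\mathcal D\ge d_0/2$.
3. If $\mathbf y$ is within $3$ of a face, the component of $\mathcal AV$ along its inner normal is at most $-C_1\tau^{-1}I'(u)V$.

These conditions are convex in $V$. A partition of unity gives a locally Lipschitz field $V(\mathbf y,u)$ satisfying them in a neighbourhood of $\mathcal N$.

Let $\vartheta(\mathbf y,u)\in[0,1]$ be a locally Lipschitz cutoff. We take $\vartheta=1$ if $\mathcal D\le3d_0/4$ and $\mathbf y\in\Omega$ is at distance at least $1$ from $\partial\Omega$. We take $\vartheta=0$ if $\mathcal D\ge d_0$ or $\mathbf y\notin\operatorname{int}\Omega$. Consider
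$$\dot u=\vartheta V,\qquad\dot{\mathbf y}=\vartheta\,\mathcal AV.$$
This flow does not increase $I$, preserves the closed set $\mathcal N$, and has bounded speed. So it exists on $\mathcal N$ for all positive times.

**Step 3: degree.** Let $\mathbf t\in[-1,1]^{n+2}$ assign a number $t_p$ to each $\mathcal G$-orbit of points. Put
$$u^{\mathbf y,\mathbf t}=\sum_{p\in Z(\mathbf y)}\sigma_p\,\big(\chi(2\,\cdot)\gamma(t_p)\big)(\cdot-p).$$
By (5.1), $I(u^{\mathbf y,\mathbf t})\le\sum_pI(\gamma(t_p))+\tau^2$. So $(\mathbf y,u^{\mathbf y,\mathbf t})\in\mathcal N$, with $\mathcal D\le d_0/4$. If some $t_p=\pm1$, then $I(u^{\mathbf y,\mathbf t})<Mc_*-\tau^2$, since $k$ is large.

Let $(\mathbf y(T),u(T))$ be the image of this point under the flow at time $T$. Let $\mathbf y^\circ$ be the centre of $\Omega$. Taking one $p$ from each orbit, define
$$\Phi_T(\mathbf y,\mathbf t)=\Big(\mathbf y(T)-\mathbf y^\circ,\ \big(P(u(T)_p)\big)_p\Big)\in\mathbb R^{2(n+2)}.$$
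This map has no zero on the boundary of $\Omega\times[-1,1]^{n+2}$. Indeed, points with $\mathbf y\in\partial\Omega$ do not move, and Lemma 5.1 excludes $t_p=\pm1$.

The map $\Phi_0$ is a product of functions of one variable, each with opposite signs at the two endpoints. So it has degree $\pm1$. Hence $\Phi_T$ has a zero for every $T\ge0$.

**Step 4: contradiction.** Take $T>2\tau^2/\nu$ and follow the trajectory of a zero of $\Phi_T$. By Lemma 5.1, its energy drops by at most $2\tau^2$ on $[0,T]$.

By property 2 and (5.2), the total variation of $\mathcal D$ while $\mathcal D\ge d_0/2$ is at most $Ck\tau$. So $\mathcal D<3d_0/4$ throughout.

By property 3, the total inward displacement from a face, while within distance $3$ of it, is at most $2C_1\tau$. The trajectory ends at $\mathbf y^\circ$, which is at distance at least $A>3$ from every face. So it never comes within distance $1$ of $\partial\Omega$.

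Thus $\vartheta=1$ along the whole trajectory. By property 1, the energy drops by at least $\nu T>2\tau^2$. This is a contradiction. ∎

### 5.3. Proof of Theorems 1.1 and 1.2

Let $(\mathbf y_k,u_k)$ be given by Proposition 5.4, and put $Z_k=Z(\mathbf y_k)$. Then $u_k$ solves (1.1). Lemma 5.2 gives $I(u_k)=k(n+2)c_*+o(1)$, which tends to infinity.

Lemma 5.3 with $\lambda=0$ gives (H). Together with the uniform exponential decay of $\mathcal S$, this is the $L^\infty$ description in Theorem 1.2. In particular, $u_k$ changes sign.

A nonzero $L^2$ function has at most one centre of radial symmetry, and $\mathcal G$ fixes only the origin. So $u_k$ could only be radial about $0$. But $u_k(r_0\mathbf e(0))\ge\delta-o(1)$. On the other hand $u_k(r_0\mathbf e(\pi/k))\to0$, because this point is at distance at least $0.49\ell$ from $Z_k$. Hence $u_k$ is nonradial.

This proves Theorem 1.2 for bounded $g$. Lemma 2.1 removes the truncation. Theorem 1.1 follows because (g1)–(g3) imply (g\*). ∎
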